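# Exact Lifshitz tails and extreme eigenvalues for Gaussian random potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Lifshitz tail of a random Schrödinger operator measures how rare its very low eigenvalues are. For $-\Delta+V$ on $\mathbb R^d$ with a stationary Gaussian potential, Halperin and Lax, and Zittartz and Langer, proposed in 1966 to compute this tail, prefactor included, from the most likely potential well. For potentials of finite variance, the rigorous results known to us are on the logarithmic scale. We determine the integrated density of states up to a factor $1+o(1)$ in every dimension. The result covers every decaying covariance that is twice differentiable or has an isotropic power singularity at the origin. Under Berman's condition we deduce that the lowest eigenvalues in a large box converge to a Poisson process, and we identify the shape of the eigenfunctions. The main step matches low eigenvalues with peaks of a smoothed field, which are counted by the Kac–Rice formula.

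## 1 Introduction

Random Schrödinger operators $-\Delta+V$ describe a quantum particle in a disordered medium. Stationary Gaussian potentials are a standard model for amorphous solids and heavily doped semiconductors (Leschke et al., 2002). Such a potential has arbitrarily deep wells, so the integrated density of states $N(E)$, the number of eigenvalues below $E$ per unit volume, is positive at all energies. Its decay as $E\to-\infty$ is called the Lifshitz tail.

Rigorous work has concentrated on the *logarithm* of the tail. For unit variance, $\log N(-\lambda)\sim-\lambda^2/2$ (Pastur, 1977; Nakao, 1977). This law does not depend on the covariance or the kinetic energy. It is also too coarse to locate individual low eigenvalues, whose spacing in a large box is of order $1/\lambda$.

The problem we address is to find the *asymptotic equivalent* of $N(-\lambda)$. Physicists compute it by the optimal fluctuation method (Halperin and Lax, 1966, 1967; Zittartz and Langer, 1966). One finds the most likely well with a given ground state energy, and then integrates over its position and over small changes of its shape. We justify this computation.

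### 1.1 Summary of contributions

Our results hold in all dimensions and require no sign condition on the covariance.

- *Exact tail.* We find $N(-\lambda)$ up to a factor $1+o(1)$. The covariances covered include $e^{-|x|^\alpha}$ for every $\alpha\in(0,2]$. The case $d=3$, $\alpha=1$ is the screened Coulomb model of Halperin and Lax.
- *The effect of roughness.* The constant contains a Fredholm determinant. It equals one for differentiable potentials and is strictly smaller for rough ones.
- *Poisson statistics and localization.* The lowest eigenvalues in a large box, together with their locations, converge to a Poisson process. Each eigenfunction approaches a deterministic profile.

### 1.2 Previous work

Heuristic calculations for correlated potentials were developed further by John et al. (1988). The logarithmic law was recently extended to fractional Laplacians by Kern and Pleschberger (2026). For twice differentiable covariances, Gärtner and König (2000) and Gärtner et al. (2000) found the second term in the logarithmic asymptotics of the associated parabolic problem.

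One-dimensional white noise can be treated by the Riccati transform. In that case the exact tail and the edge statistics are known (Halperin, 1965; McKean, 1994; Dumaz and Labbé, 2020; Kim et al., 2026). On the lattice, Poisson statistics at the edge were proved for doubly exponential i.i.d. potentials by Biskup and König (2016). The work closest to our Theorem 3 is Cannizzaro et al. (2025). They treat correlated Gaussian potentials on the lattice, in a regime where eigenfunctions concentrate on one site and first-order perturbation in the residual noise suffices. In our setting the eigenfunctions have a nontrivial profile, and for $\alpha<2$ the second-order term changes the answer.

Counting extrema of a smoothed potential is the idea of Halperin and Lax. We use a nearly deterministic Hessian both to evaluate the Kac–Rice determinant and to exclude a second peak. Green and Taylor (2025) use this device for fields with a strongly curved mean.

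We also need uniqueness and nondegeneracy for a Hartree problem with kernel $|x|^\alpha$. For the Coulomb kernel these are due to Lieb (1977) and Lenzmann (2009), and we follow Lenzmann for the non-radial modes. Riesz kernels are treated by Xia et al. (2026) and Fan et al. (2026). Our radial argument combines a decomposition into balls, as in Delgadino et al. (2022), with Krasnosel'skii's (1964) method for monotone maps.

### 1.3 Outline

Section 2 gives the model and an informal account of the results. Section 3 states the main estimate, which concerns a single cube. Sections 4 and 5 apply it to the density of states and to large boxes. Section 6 discusses its scope. The longer proofs follow the references.

## 2 Counting eigenvalues by counting peaks

### 2.1 Model

Let $V$ be a continuous, centered, stationary Gaussian field on $\mathbb R^d$ with covariance $K$. Rescaling space and energy, we may assume $K(0)=1$. We put $\gamma=1-K$.

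Since $-V$ has the same law as $V$, we study the top of the spectrum of $\Delta+V$, so that wells become peaks. For a cube $D$, let $\mu_1(D)\ge\mu_2(D)\ge\cdots$ be the Dirichlet eigenvalues of $\Delta+V$, and let $n(D,\lambda)=\#\{k:\mu_k(D)>\lambda\}$. This count is superadditive in $D$, and the integrated density of states is
$$N(-\lambda)=\lim_{|D|\to\infty}\frac{\mathbb E\,n(D,\lambda)}{|D|}=\sup_D\frac{\mathbb E\,n(D,\lambda)}{|D|}.\tag{1}$$

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the $L^2$ norm and inner product. A *unit vector* is a real $\varphi\in H^1(\mathbb R^d)$ with $\|\varphi\|=1$.

### 2.2 The tail

A unit vector $\varphi$ produces spectrum above $\lambda$ when the Gaussian variable $\langle\varphi^2,V\rangle$ exceeds $\lambda+\|\nabla\varphi\|^2$. The smallest exponent of such an event is
$$S(\lambda)=\inf_{\|\varphi\|=1}\frac{(\lambda+\|\nabla\varphi\|^2)^2}{2\langle\varphi^2,K*\varphi^2\rangle}.\tag{2}$$

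**Result 1** (Theorem 2, informal). *If $\gamma(x)$ behaves like $|x|^\alpha$ at the origin, then*
$$N(-\lambda)\sim\mathrm{const}\cdot\lambda^{\frac{d(6+\alpha)}{4+2\alpha}-1}e^{-S(\lambda)}.$$

To prove this, we smooth $V$ by the square of the optimizer in (2). An eigenvalue above $\lambda$ then corresponds to exactly one peak of the smoothed field, apart from events of negligible probability. The eigenvalue equals the height of that peak, minus a fixed kinetic energy, plus a quadratic form in the remaining noise, with error $o(1/\lambda)$.

### 2.3 Extreme eigenvalues

Distant peaks are nearly independent, which gives the second result.

**Result 2** (Theorem 3, informal). *In a cube of side $L$, the extreme eigenvalues form a Poisson process at scale $1/\lambda$ around the level $\lambda$ at which $L^dN(-\lambda)=1$. The eigenfunctions have width $\lambda^{-1/(2+\alpha)}$ and a deterministic shape.*

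## 3 Tail of the principal eigenvalue via the Kac–Rice formula

### 3.1 Preliminaries

**Assumption 1.** As $x\to0$, $\gamma(x)/\Gamma(x)\to1$, where one of the following holds:

- $\Gamma(x)=b|x|^\alpha$, with $b>0$ and $0<\alpha<2$;
- $\Gamma(x)=\frac12x'Ax$, with $A$ positive definite. In this case we set $\alpha=2$.

**Assumption 2.** $K(x)\to0$ as $|x|\to\infty$.

If $K$ is twice differentiable, Assumption 2 implies Assumption 1 with $A=-\nabla^2K(0)$.

**Notation.** The constants $c,C>0$ may change from line to line. They depend only on $d$, $K$ and parameters that are held fixed.

### 3.2 The limiting variational problem

For unit vectors $\varphi$, let
$$J_0(\varphi)=\|\nabla\varphi\|^2+\tfrac12\langle\varphi^2,\Gamma*\varphi^2\rangle,\qquad j_0=\inf J_0.$$

**Proposition 1.** *Up to sign and translation, $J_0$ has a unique minimizer $\psi_0$, which we take positive and even. It is the ground state of $-\Delta+U_0$, where $U_0=\Gamma*\psi_0^2$. Let $e_0$ be its eigenvalue and $\mathcal L_0=-\Delta+U_0-e_0$. Then the form*
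$$\mathcal Q(f)=\langle f,\mathcal L_0f\rangle+2\langle\psi_0f,\Gamma*(\psi_0f)\rangle,\qquad f\perp\psi_0,$$
*is nonnegative, and its null space is spanned by $\partial_1\psi_0,\dots,\partial_d\psi_0$.*

The proof is in Section A.2. Negative powers of $\mathcal L_0$, and of its analogues below, are defined to vanish on the ground state. Write $\psi_0\Gamma\psi_0$ for the operator with kernel $\psi_0(x)\Gamma(x-y)\psi_0(y)$, and set
$$T=-2\mathcal L_0^{-1/2}(\psi_0\Gamma\psi_0)\mathcal L_0^{-1/2}.$$
This operator is nonnegative and trace class (Section A.7). By Proposition 1 its eigenvalues $\tau_k$ are at most $1$, and exactly $d$ of them equal $1$. Define
$$\mathcal D=\prod_{\tau_k<1}(1-\tau_k)\in(0,1],\qquad\Sigma=\int\psi_0^2\,\nabla^2U_0 .$$
The matrix $\Sigma$ is positive definite, because $\Sigma_{ij}=2\langle\partial_i\psi_0,\mathcal L_0\partial_j\psi_0\rangle$. Our approximation to $N(-\lambda)$ is
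$$\bar N(\lambda)=\frac{1}{(2\pi)^{(d+1)/2}}\sqrt{\frac{\det\Sigma}{\mathcal D}}\;\lambda^{\frac{d(6+\alpha)}{4+2\alpha}-1}\,e^{-S(\lambda)}.\tag{3}$$

### 3.3 Asymptotics in a single cube

Let $\psi_{\lambda,x}(z)=\lambda^{d/(4+2\alpha)}\psi_0(\lambda^{1/(2+\alpha)}(z-x))$.

**Theorem 1.** *Suppose Assumptions 1 and 2 hold. Fix $s\in\mathbb R$, and let $D$ be a cube with side in $[\lambda^2,2\lambda^2]$. As $\lambda\to\infty$:*

*(a) $\mathbb P(\mu_1(D)>\lambda+s/\lambda)\sim e^{-s}|D|\bar N(\lambda)$.*

*(b) $\mathbb E\,n(D,\lambda+s/\lambda)\sim e^{-s}|D|\bar N(\lambda)$.*

*(c) Given $\mu_1(D)>\lambda+s/\lambda$, the positive normalized principal eigenfunction $\varphi_D$ satisfies $\inf_x\|\varphi_D-\psi_{\lambda,x}\|\to0$ in probability.*

Theorem 1 is proved in Sections A.3–A.8. By monotonicity, $s$ may be replaced by $s+o(1)$.

**Remark.** For $\alpha=2$ the profile $\psi_0$ is Gaussian, $\Sigma=A$ and $\mathcal D=1$, so that
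$$\bar N(\lambda)=(2\pi)^{-(d+1)/2}\sqrt{\det A}\,\lambda^{d-1}e^{-S(\lambda)}.$$
For $\alpha<2$ the operator $T$ is injective on $\psi_0^\perp$, so $\mathcal D<1$. Changes in the shape of the well therefore affect the leading constant exactly when the potential is rough.

**Remark.** Section A.3 gives $S(\lambda)=\lambda^2/2+(j_0+o(1))\lambda^{(4+\alpha)/(2+\alpha)}$. Further terms depend on more than $\Gamma$, which is why (3) retains the deterministic quantity (2).

## 4 The integrated density of states

**Theorem 2.** *Under Assumptions 1 and 2, $N(-\lambda)\sim\bar N(\lambda)$ as $\lambda\to\infty$. More generally, $N(-\lambda-s/\lambda)\sim e^{-s}\bar N(\lambda)$ for every fixed $s$.*

### 4.1 Proof of Theorem 2

The lower bound follows from (1) and Theorem 1(b).

For the upper bound, take cubes $D_j$ of side $\lambda^2+\lambda$ centered at the points of $\lambda^2\mathbb Z^d$. Choose $\chi_j$ supported in $D_j$ with $\sum\chi_j^2=1$ and $\sum|\nabla\chi_j|^2\le C\lambda^{-2}$. The map $\varphi\mapsto(\chi_j\varphi)_j$ is an isometry, and
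$$\langle\varphi,(\Delta+V)\varphi\rangle\le\sum_j\langle\chi_j\varphi,(\Delta+V)\chi_j\varphi\rangle+C\lambda^{-2}\|\varphi\|^2.$$
By the min–max principle, $n(Q,u)\le\sum_{D_j\cap Q\neq\emptyset}n(D_j,u-C\lambda^{-2})$ for every cube $Q$ and level $u$. Hence
$$N(-\lambda-s/\lambda)\le\lambda^{-2d}\,\mathbb E\,n\big(D_0,\lambda+(s-C/\lambda)/\lambda\big).$$
Since $|D_0|\sim\lambda^{2d}$, Theorem 1(b) completes the proof. ∎

## 5 Extreme eigenvalues in a large box

We now strengthen Assumption 2 to Berman's condition.

**Assumption 3.** $K(x)\log|x|\to0$ as $|x|\to\infty$.

Let $Q_L=(0,L)^d$, and let $\Phi_1,\Phi_2,\dots$ be real orthonormal eigenfunctions for $\mu_1(Q_L),\mu_2(Q_L),\dots$. Choose $\lambda_L\to\infty$ with $L^d\bar N(\lambda_L)=1$. Then $\lambda_L^2\sim2d\log L$.

**Theorem 3.** *Under Assumptions 1 and 3, there are random points $x_1,x_2,\ldots\in Q_L$ such that the following hold for every $k$ as $L\to\infty$.*

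*(a) The points $\big(x_i/L,\ \lambda_L(\mu_i(Q_L)-\lambda_L)\big)$, $i\le k$, converge jointly in law to the $k$ highest points of a Poisson process on $[0,1]^d\times\mathbb R$ with intensity $dx\,e^{-s}ds$.*

*(b) $\min_\pm\|\Phi_k\pm\psi_{\lambda_L,x_k}\|\to0$ in probability.*

The proof is in Appendix B. In particular, the ground state energy has Gumbel fluctuations of order $(\log L)^{-1/2}$.

## 6 Summary and discussion

We have justified the optimal fluctuation method, including its constant, for differentiable and for locally isotropic rough Gaussian potentials.

Local isotropy is needed to prove Proposition 1. We have not proved that proposition for a general anisotropic $\Gamma$ of degree $\alpha<2$. We have also not treated magnetic fields, potentials of infinite variance, or the pointwise asymptotics of the derivative of $N$.

## A Proofs for Section 3

Sections A.1–A.3 treat the deterministic variational problem. Section A.4 states three lemmas and derives Theorem 1(a) from them. The lemmas are proved in Sections A.5–A.7, and parts (b) and (c) in Section A.8.

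### A.1 Rescaling

For a small width $w>0$, put
$$\kappa=w^{-\alpha},\qquad\varepsilon=w^{2+\alpha/2},\qquad t=w^{-2-\alpha},\qquad\gamma_w(x)=\kappa\gamma(wx).$$
For $w=0$ put $\gamma_0=\Gamma$ and $\kappa=\infty$. By Assumption 2, $K$ has no nonzero period, so $K(x)<1$ for $x\ne0$. Hence $\gamma_w\to\Gamma$ locally uniformly, and
$$c\min(|x|^\alpha,\kappa)\le\gamma_w(x)\le C\min(|x|^\alpha,\kappa).$$

The field $Z(x)=w^2V(wx)$ has covariance $\varepsilon^2(\kappa-\gamma_w)$. Write $B=Z/\varepsilon$. Since $2\gamma_w(x)=\operatorname{Var}(B(x)-B(0))$, the function $\sqrt{\gamma_w}$ is subadditive. When $\int m=0$, define
$$[m]_w^2=-\langle m,\gamma_w*m\rangle=\operatorname{Var}\langle m,B\rangle,\qquad\text{so that}\qquad[m]_w\le\int|m|\sqrt{2\gamma_w}.\tag{4}$$
Passing to the limit, $[\cdot]_0$ is also a seminorm with this bound. Let
$$\|f\|_w^2=\|\nabla f\|^2+\int(1+\gamma_w)f^2,\qquad J_w(\varphi)=\|\nabla\varphi\|^2+\tfrac12\langle\varphi^2,\gamma_w*\varphi^2\rangle,$$
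and let $j_w$ be the infimum of $J_w$ over unit vectors. We use three facts.

**(F1)** If $w_n\to0$ and $\|f_n\|_{w_n}$ is bounded, then a subsequence converges in $L^2$, by Rellich's theorem. The terms in $\|\cdot\|_w$ and $J_w$ are lower semicontinuous along it.

**(F2)** Every unit vector $\varphi$ has a point $y$ in its support with $\|\varphi(\cdot+y)\|_w^2\le1+2J_w(\varphi)$. This follows by averaging $y$ against $\varphi^2$.

**(F3)** For unit vectors $\varphi,\psi$ and $H=-\Delta+\gamma_w*\psi^2$, expanding the quartic term gives
$$J_w(\varphi)-J_w(\psi)=\langle\varphi,H\varphi\rangle-\langle\psi,H\psi\rangle-\tfrac12[\varphi^2-\psi^2]_w^2.$$

Suppose $\varphi$ is a unit vector with $\|\varphi\|_w\le C$. Subadditivity gives $\gamma_w/2-C\le\gamma_w*\varphi^2\le2\gamma_w+C$. For small $w\geq0$, the operator $-\Delta+\gamma_w*\varphi^2$ therefore has a simple positive ground state of bounded energy. The maximum principle bounds it by $Ce^{-2|x|}$. By (F3), replacing $\varphi$ with this ground state does not increase $J_w$. Together with (F2), this gives a tight minimizing sequence, so minimizers exist.

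By (F3) again, each minimizer $\psi$ is, up to sign, the ground state of $-\Delta+\gamma_w*\psi^2$. Derivatives of this potential can be put on $\psi^2$. If $\|\psi\|_w\le C$, local elliptic estimates and induction then give
$$|\nabla^k\psi(x)|\le C_ke^{-|x|}\quad\text{for all }k,\text{ uniformly in small }w.\tag{5}$$

### A.2 Proof of Proposition 1

In this section we drop the subscript $0$. By (F3), $\mathcal Q$ is the second variation of $J$ at a minimizer $\psi$, so $\mathcal Q\ge0$. Differentiating $\mathcal L\psi=0$ shows that each $\partial_i\psi$ is a null vector.

If $\alpha=2$, then $J(\varphi)=\|\nabla\varphi\|^2+\frac12\int(x-\bar x)'A(x-\bar x)\varphi^2$, where $\bar x=\int x\varphi^2$. The minimizers are the translates of the harmonic oscillator ground state. Also $T$ has rank at most $d$, which proves the claim.

Now let $\alpha<2$. We use the representation
$$\Gamma(x)=c\int_0^\infty(1-e^{-a|x|^2})a^{-1-\alpha/2}\,da.\tag{6}$$
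By the Pólya–Szegő inequality and the strict rearrangement inequality (Lieb, 1977), every positive minimizer is radial and nonincreasing after a translation.

**An ordering of radial functions.** Let $B_r$ be the centered ball of radius $r$. For radial $h$, let $\bar h(r)$ be its average over $B_r$. Let $\mathcal K$ be the cone of those $h$ for which $\bar h$ is nondecreasing.

Put $n=d+2$. The uniform law on $\mathbb S^{n-1}$ projects to the uniform law on the unit ball of $\mathbb R^d$. So the mean of $\Gamma(x-y)$ over $B_r\times B_s$ is a constant times $\mathbb E|r\vartheta-s\vartheta'|^\alpha$, with $\vartheta,\vartheta'$ independent and uniform on $\mathbb S^{n-1}$. By the divergence theorem, its derivative in $r$ is
$$\beta(r,s)=c\,r^{1-n}\int_{x\in\mathbb R^n,\,|x|<r}|x-s\vartheta'|^{\alpha-2}\,dx.$$
This is a convolution of symmetric decreasing functions, so it is nonincreasing in $s$. It is also continuous, homogeneous of degree $\alpha-1$, and at least $cr(r+s)^{\alpha-2}$.

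For a radial Schwartz function $m$, put $M(s)=\int_{B_s}m-|B_s|m(s)$. Then $M'=-|B_s|m'$, so $m=\int|B_s|^{-1}1_{B_s}\,dM(s)$. Therefore
$$\overline{\Gamma*m}\,'(r)=\int_0^\infty\beta(r,s)\,dM(s).\tag{7}$$

Let $p>0$ be radial and nonincreasing, and let $g$ be smooth and radial. We record two implications.

*(i) If $h\in\mathcal K$, $\int hp=0$ and $\operatorname{div}(p\nabla g)=hp$, then $g$ is nonincreasing.*

Indeed, $h(r)\ge\bar h(r)\ge\bar h(s)$ for $s\le r$, and $p1_{B_r}$ is a mixture of the indicators of these balls $B_s$. The $p$-weighted mean of $h$ over $B_r$ is thus at most $h(r)$. So this mean is nondecreasing in $r$, and its limit is zero. Hence $\int_{B_r}hp\le0$, which gives $g'\le0$.

*(ii) If $m=pg$ is a Schwartz function, $g$ is nonincreasing and $\int m=0$, then $\Gamma*m\in\mathcal K$.*

If $g(s)\ge0$, then $m\ge m(s)$ on $B_s$. If $g(s)<0$, then $\int_{B_s}m=-\int_{B_s^c}m\ge0>m(s)$. In both cases $M(s)\ge0$. Since $M(0)=M(\infty)=0$, integration by parts in (7) proves (ii).

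For $m=\psi^2$, the measure $dM$ is a probability measure. From (7) and the smoothness of $U$ we obtain:
$$r^{1-\alpha}\bar U'(r)\text{ is nondecreasing and bounded, and }\lim_{r\to0}\bar U'(r)/r\in(0,\infty).\tag{8}$$

**Uniqueness.** Let $\psi,\phi$ be positive radial minimizers, with potentials $U,W$. The dilate $\psi_a(x)=a^{d/2}\psi(ax)$ is the ground state for $U_a(x)=a^2U(ax)$, and $\Gamma*\psi_a^2=a^{-2-\alpha}U_a$.

Suppose $U_a-W\in\mathcal K$. Apply (i) with $p=\psi_a\phi$ and $g=\log(\psi_a/\phi)$. The corresponding $h$ differs from $U_a-W$ by a constant, so $\psi_a/\phi$ is nonincreasing. Then (ii), with $m=\psi_a^2-\phi^2$ and $p=\phi^2$, gives
$$a^{-2-\alpha}U_a-W\in\mathcal K.\tag{9}$$

By (8), $U_a-W\in\mathcal K$ for large $a$. Let $a\ge1$ be the smallest such value. Also by (8), $\bar U_{a'}'/\bar U_a'\to1$ uniformly as $a'\to a$. If $a>1$, then (9) shows that a smaller value works as well. So $a=1$, and $\psi/\phi$ is nonincreasing. By symmetry $\psi=\phi$.

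**Radial null vectors.** On smooth radial functions with polynomially bounded derivatives, define
$$\mathcal Rh=-2\Gamma*\big(\psi\mathcal L^{-1}(\psi h)\big).$$
The function $g=-\psi^{-1}\mathcal L^{-1}(\psi h)$ solves $\operatorname{div}(\psi^2\nabla g)=(h-\langle\psi^2,h\rangle)\psi^2$. Also $\psi^2g$ is a Schwartz function, by the argument for (5). So (i) and (ii) show that $\mathcal R$ preserves $\mathcal K$.

Let $h_0=2U+x\cdot\nabla U$. Differentiating the dilation at $a=1$ gives $\mathcal Rh_0=h_0-(2+\alpha)U$. By (8), $h_0\in\mathcal K$.

If $f$ is a radial null vector, then $\mathcal Lf+2\psi\,\Gamma*(\psi f)$ is a multiple of $\psi$. So $h=2\Gamma*(\psi f)$ satisfies $f=-\mathcal L^{-1}(\psi h)$ and $\mathcal Rh=h$. Smoothness and (7) give $|\bar h'(r)|\le C\min(r,r^{\alpha-1})$. Thus $CU\pm h\in\mathcal K$ for a suitable $C$. Apply $\mathcal R^j$ and sum over $0\le j<k$. Since $\mathcal R^kh_0\in\mathcal K$, we get
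$$\frac{C}{2+\alpha}h_0\pm kh\in\mathcal K\quad\text{for all }k.$$
Hence $h$ is constant and $f=0$.

**Non-radial null vectors.** The form $\mathcal Q$ splits over spherical harmonics. For $d\ge2$, in degree $l\ge1$ it is
$$\mathcal Q_l(F)=\int\Big(F'^2+\big(\tfrac{l(l+d-2)}{r^2}+U-e\big)F^2\Big)r^{d-1}dr-\iint k_l(r,s)F(r)F(s)\,dr\,ds.$$
By (6), $k_l(r,s)$ is a mixture of the Bessel functions $I_{l+d/2-1}(2ars)$, with positive weights that do not depend on $l$. These functions are positive and decrease with $l$. So for $l\ge2$ and $F\neq0$,
$$\mathcal Q_l(F)>\mathcal Q_1(|F|)\ge0.$$

Since $k_1>0$, a null vector of $\mathcal Q_1$ cannot change sign. Its null space is therefore spanned by $\psi'$. For $d=1$ only the odd sector occurs, and the same argument applies because $(r+s)^\alpha>|r-s|^\alpha$. ∎

### A.3 Stability and the choice of width

By (F1), (F2) and Proposition 1, $j_w\to j_0$. Moreover, nonnegative unit vectors with $J_w\to j_0$ converge in $L^2$ to $\psi_0$ after translation. Fix positive minimizers $\psi=\psi_w\to\psi_0$ with $\|\psi\|_w\le C$, and write
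$$\rho=\psi^2,\quad U=\gamma_w*\rho,\quad e=\|\nabla\psi\|^2+\langle\rho,U\rangle,\quad\mathcal L=-\Delta+U-e,\quad v=\kappa-\langle\rho,U\rangle.$$
Then $U\to U_0$ locally uniformly, and $e\to e_0$. We also have
$$\|f\|_w^2\le C\big(\langle f,\mathcal Lf\rangle+\|f\|^2\big)\text{ for all }f,\qquad\|f\|_w^2\le C\langle f,\mathcal Lf\rangle\text{ for }f\perp\psi.\tag{10}$$
The first bound holds because $U\ge\gamma_w/2-C$. The second follows from the first, from (F1), and from the simplicity of the ground state of $\mathcal L_0$.

With $\delta(\varphi)=J_w(\varphi)-j_w$, (F3) becomes
$$\delta(\varphi)=\langle\varphi,\mathcal L\varphi\rangle-\tfrac12[\varphi^2-\rho]_w^2.\tag{11}$$

**Lemma 1.** *For small $w$ and every unit vector $\varphi\ge0$, some $y$ within distance $1$ of the support of $\varphi$ satisfies $\delta(\varphi)\ge c\|\varphi(\cdot+y)-\psi\|_w^2$.*

*Proof.* Otherwise there are $w_n\to0$ and $\varphi_n$ for which the inequality with $c=1/n$ fails at every admissible $y$. By (F2), $\delta(\varphi_n)\to0$.

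Translate $\varphi_n$ to minimize $r_n=\|\varphi_n-\psi\|$. Then $r_n\to0$. This translation is admissible, and it is at bounded distance from the one in (F2). So $r_n>0$ and $\|\varphi_n\|_{w_n}\le C$.

Put $f_n=(\varphi_n-\psi)/r_n$. Then $f_n\perp\partial_i\psi$ and $\langle f_n,\psi\rangle=-r_n/2$. By (11),
$$\langle f_n,\mathcal Lf_n\rangle-\tfrac12[f_n(\varphi_n+\psi)]_{w_n}^2<\|f_n\|_{w_n}^2/n.$$
The bracket is bounded by (4), so $\|f_n\|_{w_n}$ is bounded by (10). Along a subsequence, $f_n\to f$ in $L^2$. By (4) the bracket converges to $2[f\psi_0]_0$, and hence $\mathcal Q(f)\le0$. But $f$ is a unit vector orthogonal to $\psi_0$ and to every $\partial_i\psi_0$. This contradicts Proposition 1. ∎

Given a large $\lambda$, we choose $w$ so that
$$w^2\lambda=\kappa-e.\tag{12}$$
To see that this is possible, undo the scaling. The functional $w^{-2}J_w$ becomes $\|\nabla\varphi\|^2+\frac t2\langle\varphi^2,\gamma*\varphi^2\rangle$, which changes by at most $|t-t'|/2$ when $t$ is replaced by $t'$. By Lemma 1, both of its terms at the minimizer are continuous in $t$. So $w^{-2}(\kappa-e)$ is continuous in $t$, and it is asymptotic to $t$. Thus (12) has a solution, with $t\sim\lambda$.

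In rescaled variables the quotient in (2) is $\varepsilon^{-2}a_1^2/(2a_2)$, where $a_1=\kappa-e+\|\nabla\varphi\|^2$ and $a_2=\kappa-\langle\varphi^2,\gamma_w*\varphi^2\rangle$. We have $a_1^2/(2a_2)\ge a_1-a_2/2=\kappa/2-e+J_w(\varphi)$. Equality holds at $\psi$, where $a_1=a_2=v$. Therefore
$$S:=S(\lambda)=\frac{v}{2\varepsilon^2}=\frac{\kappa/2-e+j_w}{\varepsilon^2}.\tag{13}$$

### A.4 Proof of Theorem 1(a)

Let $\tilde D=D/w$. The eigenvalues of $\Delta+Z$ on $\tilde D$ are $\tilde\mu_k=w^2\mu_k(D)$. The level $\lambda+s/t$ becomes
$$u_s=\kappa-e+\varepsilon^2s=v-\|\nabla\psi\|^2+\varepsilon^2s.$$
Since $t\sim\lambda$, it suffices to treat these levels.

Put $\ell=\lambda^3$, which is much larger than the diameter of $\tilde D$. Define
$$\omega(x)=\sqrt{1+\gamma_w(x)}\,(1+|x|/\ell),\qquad|f|_*=\sup_x\frac{|f(x)-\langle\rho,f\rangle|}{\omega(x)},\qquad\theta=\varepsilon\log\lambda.$$
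On the unit cube at $z$, the field $(B-\langle\rho,B\rangle)/\omega$ has standard deviation at most $C/(1+|z|/\ell)$. By Dudley's bound, so does its expected supremum obey this estimate. The Borell–TIS inequality and a sum over cubes give
$$\mathbb P(|B|_*>a)\le C\ell^de^{-ca^2},\qquad\mathbb E|B|_*^2\le C\log\lambda.\tag{14}$$

Define the smoothed field and the deviation from the optimal well by
$$X(y)=\langle\rho,Z(y+\cdot)\rangle,\qquad\eta_y=Z(y+\cdot)-(\kappa-U).$$
The second-order correction is $q(f)=\langle\psi f,\mathcal L^{-1}\psi f\rangle$. It ignores additive constants, and $0\le q(f)\le C|f|_*^2$. The predicted eigenvalue at $y$ is
$$Y(y)=X(y)-\|\nabla\psi\|^2+q(\eta_y).$$
Call $y$ a *regular peak* if $\nabla X(y)=0$ and $|\eta_y|_*\le C_1\theta$, where $C_1\ge1$ is a large constant.

**Lemma 2.** *The probability that $\tilde\mu_1>u_s$, while $|\eta_y|_*>\theta$ for all $y$ within distance $2$ of $\tilde D$, is at most $e^{-S-c\log^2\lambda}$ for large $\lambda$.*

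**Lemma 3.** *For a suitable $C_1$ and all large $\lambda$, the following hold, with deterministic error bounds.*

*(i) If $|\eta_y|_*\le\theta$, there is a regular peak within distance $1$ of $y$.*

*(ii) The cube $\tilde D$ contains at most one regular peak. At any regular peak, $\nabla^2X=-\Sigma+o(1)$.*

*(iii) A regular peak $y$ within distance $3$ of $\tilde D$ satisfies $\tilde\mu_1\le Y(y)+o(\varepsilon^2)$. If $\operatorname{dist}(y,\tilde D^c)\ge2/w$, then $\tilde\mu_1=Y(y)+o(\varepsilon^2)$.*

**Lemma 4.** *The expected number of regular peaks with $Y(y)>u_s$, per unit volume, is $(1+o(1))e^{-s}w^d\bar N(\lambda)$.*

Fix $a>0$. By Lemma 3(ii) and (iii), $\mathbb P(\tilde\mu_1>u_s)$ is at least the expected number of regular peaks with $Y>u_{s+a}$ at distance at least $2/w$ from $\tilde D^c$. By Lemma 2 and Lemma 3(i) and (iii), it is at most $e^{-S-c\log^2\lambda}$ plus the expected number with $Y>u_{s-a}$ within distance $3$ of $\tilde D$. Both regions have volume $(1+o(1))w^{-d}|D|$. Apply Lemma 4 and let $a\to0$. ∎

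### A.5 Proof of Lemma 2

Cover the $1$-neighborhood of $\tilde D$ by a grid of mesh $\varepsilon$, with at most $\lambda^C$ points. Shifts of length at most $1$ are uniformly bounded in $\|\cdot\|_w$, and $\|\psi(\cdot+h)-\psi\|_w\le C|h|$ for such shifts. By Lemma 1, the principal eigenfunction, translated by some grid point, lies in
$$\Psi=\big\{\varphi:\ \|\varphi\|=1,\ \operatorname{supp}\varphi\subset\{|x|\le\ell\},\ \delta(\varphi)\ge c\|\varphi-\psi\|_w^2-C\varepsilon^2\big\}.$$
By stationarity and a union bound, it suffices to treat the event
$$\mathcal E=\Big\{\sup_{\varphi\in\Psi}\big(\langle\varphi^2,Z\rangle-\|\nabla\varphi\|^2\big)>u_s,\ \ |\eta_0|_*>\theta\Big\}.$$

We have $\operatorname{Var}X(0)=\varepsilon^2v$ and $\operatorname{Cov}(Z(x),X(0))=\varepsilon^2(\kappa-U(x))$. Define $d\tilde{\mathbb P}=\exp(X(0)/\varepsilon^2-S)\,d\mathbb P$. Under $\tilde{\mathbb P}$, the field $\tilde B=\eta_0/\varepsilon$ has the original law of $B$.

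The supremum in $\mathcal E$ equals $\kappa-e+\langle\rho,\eta_0\rangle+\varepsilon^2R$, where
$$R=\sup_{\varphi\in\Psi}\big(\varepsilon^{-1}\langle\varphi^2-\rho,\tilde B\rangle-\varepsilon^{-2}\langle\varphi,\mathcal L\varphi\rangle\big).$$
Since $X(0)=v+\langle\rho,\eta_0\rangle$,
$$\mathbb P(\mathcal E)=e^{-S}\,\tilde{\mathbb E}\big[e^{-\langle\rho,\eta_0\rangle/\varepsilon^2};\mathcal E\big]\le e^{-S-s}\,\tilde{\mathbb E}\big[e^R;|\tilde B|_*>\log\lambda\big].\tag{15}$$

For $\varphi\in\Psi$, put $m=\varphi^2-\rho$ and $r=\|\varphi-\psi\|_w$. By Cauchy–Schwarz,
$$\int|m|\omega\le\|\varphi-\psi\|\,(\|\varphi\omega\|+\|\psi\omega\|)\le C\min(r,2)(1+r)\le Cr.$$
So $[m]_w\le Cr$ and $|\langle m,\tilde B\rangle|\le Cr|\tilde B|_*$. Take a fixed $p>1$ close to $1$. Inequality (19) below, together with (11) and (14), gives
$$\begin{aligned}\log\tilde{\mathbb E}e^{pR}&\le\tilde{\mathbb E}\sup_{\varphi\in\Psi}\Big(\frac p\varepsilon\langle m,\tilde B\rangle+\frac{p^2-p}{2\varepsilon^2}[m]_w^2-\frac p{\varepsilon^2}\delta(\varphi)\Big)\\&\le C+\tilde{\mathbb E}\sup_{r\geq0}\Big(\frac{Cr}{\varepsilon}|\tilde B|_*-\frac{cr^2}{\varepsilon^2}\Big)\le C\log\lambda.\end{aligned}$$
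Hölder's inequality and (14) now bound (15) by $\lambda^Ce^{-S-c\log^2\lambda}$. ∎

### A.6 Proof of Lemma 3

Write $\hat\eta=\eta_y-\langle\rho,\eta_y\rangle$, and let $g(h)=\langle\rho(\cdot-h),\kappa-U\rangle$. Then
$$X(y+h)-X(y)=g(h)-g(0)+\langle\rho(\cdot-h),\hat\eta\rangle.\tag{16}$$
The function $g$ is even, $\Sigma_w:=-\nabla^2g(0)\to\Sigma$, and $\nabla^3g$ is bounded on the unit ball. By (5), the last term in (16) is $O(|\eta_y|_*)$ in $C^2$ on that ball.

So if $|\eta_y|_*=O(\theta)$, then $\nabla X(y)=O(\theta)$ and $\nabla^2X(y)=-\Sigma+o(1)$. Moreover, $X$ is uniformly concave on a ball of fixed radius $r_0$ around $y$.

**Part (i).** Concavity gives a critical point $y+h$ with $|h|\le C\theta$. There,
$$\eta_{y+h}(x)=\eta_y(x+h)+U(x)-U(x+h).$$
Subadditivity gives $|\gamma_w(x-z)-\gamma_w(x)|\le\gamma_w(z)+2\sqrt{\gamma_w(x)\gamma_w(z)}$. Integrating against $\nabla\rho(z)$ yields $|\nabla U|\le C\omega$. Also $\omega(x+h)\le C\omega(x)$. Hence $|\eta_{y+h}|_*\le C_1\theta$ for a suitable $C_1$.

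**Part (ii).** Suppose $y$ and $y+h$ are distinct regular peaks in $\tilde D$. By concavity, $|h|\ge r_0$. Apply (16) at both points and add:
$$g(0)-g(h)\le C\theta\,\omega(h).$$
The left side is at least $\gamma_w(h)/4-C$, which exceeds $c\,\omega(h)$ outside a fixed ball. It also equals $\frac12[\rho(\cdot-h)-\rho]_w^2$. On that fixed ball this converges uniformly to $\frac12[\psi_0^2(\cdot-h)-\psi_0^2]_0^2$.

The limit is positive for $h\neq0$. For $\alpha=2$ it equals $h'Ah/2$, and for $\alpha<2$ we have $[m]_0^2=c\int|\hat m(k)|^2|k|^{-d-\alpha}dk$. So the left side is at least $c\,\omega(h)$ in all cases. This is impossible, because $\theta\to0$.

**Part (iii).** We have
$$\tilde\mu_1=X(y)-\|\nabla\psi\|^2+\sup_\varphi\langle\varphi,(\hat\eta-\mathcal L)\varphi\rangle,$$
where $\varphi$ ranges over unit vectors in $H_0^1(\tilde D-y)$.

For the upper bound, write $\varphi=a\psi+f$ with $f\perp\psi$ and $|a|\le1$. Outside $\{|x|\le\ell\}$ we have $f=-a\psi$. So (5) and (10) give $|\langle f,\hat\eta f\rangle|\le C\theta\langle f,\mathcal Lf\rangle+Ce^{-\ell}$. Since $\langle\psi,\hat\eta\psi\rangle=0$,
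$$\langle\varphi,(\hat\eta-\mathcal L)\varphi\rangle\le2a\langle\psi\hat\eta,f\rangle-(1-C\theta)\langle f,\mathcal Lf\rangle+Ce^{-\ell}\le q(\eta_y)+O(\theta^3).$$

For the lower bound, take $f=\mathcal L^{-1}(\psi\hat\eta)$ and $u=\psi+f$. Then $\|f\|_w\le C\theta$ and $\mathcal Lu=\psi\hat\eta$. Let $\chi$ be a cutoff equal to $1$ on $\{|x|\le1/w\}$ and supported in $\{|x|<2/w\}$, with $|\nabla\chi|\le Cw$. Then $\|\chi u\|^2=1+O(\theta^2)$, and
$$\langle\chi u,(\hat\eta-\mathcal L)\chi u\rangle=\langle\chi^2u,\hat\eta f\rangle-\|u\nabla\chi\|^2=q(\eta_y)+O(\theta^3+\theta^2w^2).$$
All these errors are $o(\varepsilon^2)$. ∎

### A.7 Proof of Lemma 4

The field $X$ has covariance $\varepsilon^2g$. So $\nabla X(0)$ has covariance $\varepsilon^2\Sigma_w$ and is independent of $X(0)$. By the Kac–Rice formula (20) and Lemma 3(ii), the required intensity is
$$(1+o(1))\frac{\sqrt{\det\Sigma}}{(2\pi)^{d/2}\varepsilon^d}\,P,\qquad P=\mathbb P\big(|\eta_0|_*\le C_1\theta,\ Y(0)>u_s\,\big|\,\nabla X(0)=0\big).\tag{17}$$

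**Integrating over the height.** Write $X(0)=v+\varepsilon^2\xi$. Under the conditioning,
$$\eta_0=\varepsilon^2\xi(\kappa-U)/v+\varepsilon B^\circ.$$
Here $B^\circ$ is independent of $\xi$, and has the law of $B$ given $\langle\rho,B\rangle=0$ and $\langle\nabla\rho,B\rangle=0$. By Anderson's inequality, $B^\circ$ also satisfies (14). The density of $\xi$ is
$$\frac{\varepsilon}{\sqrt{2\pi v}}\exp\Big(-S-\xi-\frac{\varepsilon^2\xi^2}{2v}\Big),\qquad\text{with}\quad\frac{\varepsilon}{\sqrt v}\sim\frac1\lambda.$$

The condition $Y(0)>u_s$ reads $\xi>s-q(\eta_0)/\varepsilon^2$. On the event in (17), this forces $\xi\ge-C\log^2\lambda$. The range $\xi>\log^3\lambda$ contributes $o(e^{-S}/\lambda)$.

For $|\xi|\le\log^3\lambda$ we have $|\eta_0/\varepsilon-B^\circ|_*\le C\varepsilon\log^3\lambda$, because $U\le C\kappa$ and $v\sim\kappa$. Thus $q(\eta_0)/\varepsilon^2=q(B^\circ)+o(1)$, uniformly on $\{|\eta_0|_*\le C_1\theta\}$. That event holds whenever $|B^\circ|_*\le\frac12\log\lambda$. Integrating over $\xi$ gives
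$$(1-o(1))\,\mathbb E\big[e^{q(B^\circ)};|B^\circ|_*\le\tfrac12\log\lambda\big]\le\sqrt{2\pi}\,\lambda e^{S+s}P\le(1+o(1))\,\mathbb Ee^{q(B^\circ)}.\tag{18}$$

**The determinant.** The Gaussian vector $G=\sqrt2\,\mathcal L^{-1/2}(\psi B)$ satisfies $q(B)=\|G\|^2/2$. Its covariance is $T_w=2\mathcal L^{-1/2}\Theta_w\mathcal L^{-1/2}$, where $\Theta_w$ is the covariance of $\psi\cdot(B-\langle\rho,B\rangle)$. The kernel of $\Theta_w$ is
$$\psi(x)\big(U(x)+U(z)-\langle\rho,U\rangle-\gamma_w(x-z)\big)\psi(z).$$
These nonnegative operators converge in Hilbert–Schmidt norm, and their traces $\langle\rho,U\rangle$ converge to the trace of the limit. So they converge in trace norm. Strong resolvent convergence and the gap in (10) give $\mathcal L^{-1/2}\to\mathcal L_0^{-1/2}$ strongly. Hence $T_w\to T$ in trace norm.

Differentiating $\mathcal L\psi=0$ shows that
$$f_i=\mathcal L^{1/2}\partial_i\psi=-\mathcal L^{-1/2}(\psi\,\partial_iU)$$
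satisfies $T_wf_i=f_i$. Moreover, $\langle G,f_i\rangle=\langle\partial_i\rho,B\rangle/\sqrt2$. Conditioning on $\nabla X(0)=0$ therefore subtracts from $T_w$ the orthogonal projection onto the span of the $f_i$. This projection converges to the projection $\Pi$ onto $\ker(I-T)$.

Conditioning on $X(0)$ subtracts a further rank-one operator, with trace $2\|\mathcal L^{-1/2}(\psi U)\|^2/v\to0$. So the conditional covariance $T_w^\circ$ converges to $T-\Pi$ in trace norm. By Proposition 1, $\|T-\Pi\|<1$. For $p\ge1$ close to $1$,
$$\mathbb Ee^{pq(B^\circ)}=\det(I-pT_w^\circ)^{-1/2}\longrightarrow\det\big(I-p(T-\Pi)\big)^{-1/2}.$$
Taking $p>1$ gives uniform integrability. Taking $p=1$ then shows that both outer expressions in (18) tend to $\mathcal D^{-1/2}$.

Substitute this into (17), and use $(\varepsilon w)^{-d}=t^{d(6+\alpha)/(4+2\alpha)}$ and $t\sim\lambda$. ∎

### A.8 Proof of Theorem 1(b) and (c)

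Consider a family of pairs $(\varrho,k)$, where $\varrho$ is a probability density on $\tilde D$ and $k\ge0$. Suppose that $k+\frac12\langle\varrho,\gamma_w*\varrho\rangle\ge j_w+2c$ throughout the family. Let $F=\sup(\langle\varrho,Z\rangle-k)$.

We have $\mathbb E\sup_{\tilde D}Z\le Cw^2\sqrt{\log\lambda}=o(1)$. So (19) gives
$$\varepsilon^2\log\mathbb Ee^{F/\varepsilon^2}\le\kappa/2-j_w-2c+o(1).$$
By Markov's inequality and (13), $\mathbb P(F>u_s)\le e^{-S-c/\varepsilon^2}\le e^{-S-c\lambda}$.

For (c), apply this bound to $(\varphi^2,\|\nabla\varphi\|^2)$, over unit vectors $\varphi\ge0$ that stay a fixed distance from all translates of $\psi_0$. The first paragraph of Section A.3 supplies the gap $2c$.

For (b), apply it to $\varrho=(\varphi_1^2+\varphi_2^2)/2$ and $k=(\|\nabla\varphi_1\|^2+\|\nabla\varphi_2\|^2)/2$, over orthonormal pairs. Then $F=(\tilde\mu_1+\tilde\mu_2)/2$.

Suppose there were no gap. Then (F1) and (F2) would give an orthonormal pair with $k+\frac12\langle\varrho,\Gamma*\varrho\rangle\le j_0$. Since $\|\nabla\sqrt\varrho\|^2\le k$, we would have $\sqrt\varrho=\psi_0$ after translation, and $k=\|\nabla\psi_0\|^2$. This gives $\sum_i\langle\varphi_i,\mathcal L_0\varphi_i\rangle=0$, which is impossible because $\ker\mathcal L_0$ is one-dimensional. Hence $\mathbb P(\tilde\mu_2>u_s)\le e^{-S-c\lambda}$.

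Finally, comparison with the Laplacian gives $n:=n(D,\lambda+s/t)\le C|D|(\sup_DV)_+^{d/2}$. Split according to whether $\sup_DV\le2\lambda$, and use Borell–TIS:
$$\mathbb E(n-1)_+\le\lambda^Ce^{-S-c\lambda}+e^{-(2-o(1))\lambda^2}=o(\bar N(\lambda)).$$
So (b) follows from (a). ∎

## B Proofs for Section 5

Write $\lambda=\lambda_L$. Divide $Q_L$ into congruent blocks of side $(1+o(1))L^{3/4}$. In each block, stay at distance $L^{1/2}$ from the boundary and pack cubes $D_j$ of side $\lambda^2$, separated by distance $\lambda$. These cubes fill a fraction $1-o(1)$ of $Q_L$.

Let $Lz_j$ be the center of $D_j$, and put $\xi_j=\lambda(\mu_1(D_j)-\lambda)$. For a block $\mathcal B$, let $\xi_{\mathcal B}$ be the largest $\xi_j$ in it. Put $p_L=|\mathcal B|/L^d\sim L^{-d/4}$.

### B.1 One block

For $i\ne j$, the sum $\mu_1(D_i)+\mu_1(D_j)$ is at most the supremum of $V(x)+V(x')$ over $D_i\times D_j$. This field has variance $2+o(1)$ and expected supremum $O(\sqrt{\log\lambda})$. By Borell–TIS,
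$$\mathbb P(\xi_i>s,\ \xi_j>s)\le e^{-(1-o(1))\lambda^2}=L^{-2d+o(1)}.$$
A block contains at most $L^{3d/2}$ pairs. Bonferroni's inequality and Theorem 1(a) therefore give
$$\mathbb P(\xi_{\mathcal B}>s)\sim e^{-s}p_L.$$

We also need a bound that is uniform in $s$. For $\lambda/2\le\lambda'\le\lambda$, insert the optimizer for $S(\lambda')$ into (2). This gives $S(\lambda)-S(\lambda')\le2\lambda(\lambda-\lambda')$. By (1) and Theorem 2,
$$\mathbb P(\xi_{\mathcal B}>s)\le Cp_Le^{2|s|}\quad\text{for all }s.$$
For $s<-\lambda^2/2$ this holds because the right side exceeds one.

### B.2 Decoupling the blocks

Let $\sigma^2=\lambda^2\sup_{|x|\ge L^{1/2}}|K(x)|$. By Assumption 3, $\sigma\to0$. Take a further independent copy of the field on each block, with maxima $\xi'_{\mathcal B}$. Let $g$ and the $g_{\mathcal B}$ be independent standard normal variables.

Each $\xi_{\mathcal B}$ is a supremum of Gaussian variables $\lambda\langle\varphi^2,V\rangle$ minus constants. Their covariances across different blocks lie in $[-\sigma^2,\sigma^2]$. For arbitrary levels $s_{\mathcal B}$, Slepian's inequality gives
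$$\begin{aligned}\mathbb P(\xi_{\mathcal B}+\sigma g_{\mathcal B}\le s_{\mathcal B}\ \forall\mathcal B)&\le\mathbb P(\xi'_{\mathcal B}+\sigma g\le s_{\mathcal B}\ \forall\mathcal B),\\\mathbb P(\xi'_{\mathcal B}+\sigma g_{\mathcal B}\le s_{\mathcal B}\ \forall\mathcal B)&\le\mathbb P(\xi_{\mathcal B}+\sigma g\le s_{\mathcal B}\ \forall\mathcal B).\end{aligned}$$

The common shift $\sigma g$ tends to zero. For bounded levels and any fixed $a\in(0,1)$, Section B.1 shows that an individual shift moves a given maximum across its level with probability at most
$$Cp_L\big(a+o(1)+\mathbb E[e^{2\sigma|g|};\sigma|g|>a]\big).$$
There are $1/p_L$ blocks, so with probability tending to one no such crossing occurs.

Now partition $[0,1]^d$ into $m$ congruent cubes $I_i$. The preceding bounds give
$$\mathbb P\Big(\max_{z_j\in I_i}\xi_j\le s_i\ \text{ for all }i\Big)\longrightarrow\exp\Big(-\frac1m\sum_ie^{-s_i}\Big).$$
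By Theorem 1(a), the expected number of points above $s$ that are not maximal in their own $I_i$ tends to
$$e^{-s}-m\big(1-\exp(-e^{-s}/m)\big)=O(1/m).$$
Letting $m\to\infty$, the points $(z_j,\xi_j)$ above any fixed level converge in law to those of the stated Poisson process.

### B.3 Proof of Theorem 3

Dirichlet bracketing gives $n(Q_L,\lambda+s/\lambda)\ge\#\{j:\xi_j>s\}$. The mean of the right side tends to $e^{-s}$. By (1) and Theorem 2, the mean of the left side is at most $e^{-s}+o(1)$. So for each $s$, the two integers agree with probability tending to one. It follows that $\lambda(\mu_k(Q_L)-\lambda)$ differs from the $k$th largest $\xi_j$ by $o_{\mathbb P}(1)$.

Let $\varphi_k$ be the principal eigenfunction of the corresponding cube, extended by zero. Let $P_k$ and $P_k'$ be the projections onto the spans of $\Phi_1,\dots,\Phi_k$ and of $\varphi_1,\dots,\varphi_k$. Writing $\mu_i=\mu_i(Q_L)$, the spectral theorem gives
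$$\tfrac12(\mu_k-\mu_{k+1})\|P_k-P_k'\|_{\rm HS}^2\le\sum_{i\le k}\big(\mu_i-\langle\varphi_i,(\Delta+V)\varphi_i\rangle\big)=o_{\mathbb P}(1/\lambda).$$
The variable $\lambda(\mu_k-\mu_{k+1})$ converges in law to a positive limit. Hence $P_k-P_k'\to0$ in probability for every $k$, and so $\min_\pm\|\Phi_k\pm\varphi_k\|\to0$.

By Theorem 1(c) and a union bound over the cubes, $\|\varphi_k-\psi_{\lambda,x_k}\|\to0$ in probability for some $x_k$ in the cube supporting $\varphi_k$. That cube has diameter $o(L)$, so both claims follow. ∎

## C Technical results

### C.1 Gaussian suprema

We use the inequalities of Borell–TIS, Dudley and Slepian in their standard forms (Adler and Taylor, 2007). Under Assumption 1, they bound the expected supremum of $V$ over a cube of side $R\ge2$ by $C\sqrt{\log R}$.

Let $g$ be a standard Gaussian vector and let $F$ be Lipschitz. The infimal convolution inequality (Bobkov and Götze, 1999; see also Maurey, 1991) gives
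$$\log\mathbb Ee^{F(g)}\le\mathbb E\sup_h\{F(g+h)-|h|^2/2\}.$$
Apply this to a finite maximum of affine functions and pass to the limit. For a separable centered Gaussian process $(G_i)$ and constants $a_i$, we obtain
$$\log\mathbb E\exp\sup_i(G_i-a_i)\le\mathbb E\sup_i\big(G_i+\tfrac12\operatorname{Var}G_i-a_i\big).\tag{19}$$

### C.2 Kac–Rice formula with marks

The field $X$ is smooth, and $\nabla X(0)$ has a nondegenerate Gaussian density $p$. For a Borel set $E$ and a Borel functional $F\ge0$,
$$\mathbb E\sum_{y\in E:\,\nabla X(y)=0}F(Z(y+\cdot))=|E|\,p(0)\,\mathbb E\big[|\det\nabla^2X(0)|\,F(Z)\,\big|\,\nabla X(0)=0\big].\tag{20}$$
For bounded continuous $F$ depending on finitely many values of $Z$, this is Theorem 6.4 of Azaïs and Wschebor (2009), combined with stationarity. For bounded $E$, both sides define finite measures on path space, so the identity extends to all Borel $F$.
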